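# Order by quantum disorder in the Kitaev, compass and 120° models at large spin

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study three quantum spin models whose classical ground states form a continuum: the Kitaev honeycomb model, the compass model and the 120° model. Spin-wave theory predicts that the zero-point energy selects finitely many patterns from this continuum, and that the infinite system orders in one of them. We prove this for all large spins $S$, in the ground state and at temperatures up to order $S/\log S$. In particular, the spin-$S$ Kitaev model spontaneously breaks translation symmetry, as predicted by Baskaran, Sen and Shankar, and the compass model has a first-order quantum phase transition. The selection rule is the counterpart of the one that governs small-noise ergodic control.

*MSC:* Primary 82B26; secondary 82B10, 81Q20.

*Keywords:* order by disorder, Kitaev model, zero-point energy, equilibrium selection, reflection positivity.

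## 1. Introduction

A classical magnet can have many more ground states than its symmetries account for. Thermal fluctuations may favor some of them [VBCC80], and so may quantum fluctuations at zero temperature [She82, Hen89]. The second effect, *order by quantum disorder*, is a standard explanation of order in frustrated magnets and orbital systems [NB15]. It is derived from a harmonic approximation, which gives no control of the infinite system. We establish it for the models described next.

### 1.1. The models

Each site $r$ of a lattice $\mathbb G$ carries a spin-$S$ operator $\mathbf S_r=(S^x_r,S^y_r,S^z_r)$, and each edge $e$ carries a unit vector $n_e$. The formal Hamiltonian is
$$-\sum_{e=\{r,r'\}}(n_e\cdot\mathbf S_r)(n_e\cdot\mathbf S_{r'}).\tag{1.1}$$
With $n(\phi):=(\sin\phi,0,\cos\phi)$, we consider the following cases.

- **(K)** *The Kitaev model* [Kit06]. Here $\mathbb G$ is the honeycomb lattice, and $n_e$ is $\hat x$, $\hat y$ or $\hat z$ according to the direction of $e$.
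- **(C)** *The compass model.* Here $\mathbb G=\mathbb Z^d$ with $d=2$. Edges in direction $\alpha$ carry $n_\alpha=n(\phi_\alpha)$, where $\phi_1=0$ and $\phi_2=\pi/2$.
- **(O)** *The 120° model.* This is defined in the same way, with $d=3$ and $\phi_\alpha=2\pi(\alpha-1)/3$.

Since $|\mathbf S_r|^2=S(S+1)$, the Hamiltonian (1.1) differs by a constant per site from
$$H:=\sum_jA_j^2,\qquad A_e:=\tfrac1{\sqrt2}\,n_e\cdot(\mathbf S_r-\mathbf S_{r'}),\qquad A_r:=\sqrt{d/2}\;S^y_r.\tag{1.2}$$
The index $j$ runs over the edges in (K), and over the edges and sites in (C) and (O). In (K), edges are oriented from the even to the odd sublattice.

Write $A_j=\sum_rv_{j,r}\cdot\mathbf S_r$. For a configuration $\sigma$ of unit vectors, put $a_j(\sigma):=\sum_rv_{j,r}\cdot\sigma_r$. The classical ground states form the set
$$\mathcal Z:=\{\sigma: a_j(\sigma)=0\text{ for all }j\}.$$
It is a continuum, although none of the models has a continuous spin-rotation symmetry.

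For (K), Baskaran, Sen and Shankar [BSS08] predicted from spin-wave theory that at large $S$ the ground state is a dimer crystal with a tripled unit cell. This picture is developed in [RSP18]. The effect should be purely quantum, since the classical model appears not to order [CRD10]. For (C), numerical studies at $S=1/2$ indicate a first-order transition in the ground state when the two couplings are equal [DBM05, ODV09].

Thermal order by disorder was proved for classical spins in [BCK04, BCN05]. The closest earlier result for quantum spins is that of Biskup, Chayes and Starr [BCS07], who proved order in (C) and (O) for large $S$. In our normalization their inverse temperature $\beta$ is at most of order $S^{-3/2}$. The selection is then still thermal, and the ground state is out of reach. Deleporte [Del20] proved selection by the zero-point energy for a fixed finite number of spins. Quantum perturbations of discrete classical models are treated in [DFFR96]. We know of no earlier proof that zero-point selection from a continuum produces long-range order.

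Our starting point is the work of Arapostathis, Biswas and Borkar [ABB18] on diffusions with small noise and expensive control. At the critical scaling, they show that holding the process at an equilibrium costs $\Lambda^+(M)$, the sum of the unstable eigenvalues of the linearization $M$. Completing a square gives the lower bound, and a Gaussian competitor gives the upper bound. Limits of optimal laws are therefore carried by the cheapest equilibria.

We follow this scheme with $1/S$ as the noise level and a matrix of Poisson brackets in place of $M$. Two further tasks arise in infinite volume. The cost must be minimized over an infinite-dimensional set, and concentration must be upgraded to a Peierls estimate.

Section 2 finds the minimizers, and Section 3 proves concentration. Section 4 bounds the response to local fields, and Section 5 derives long-range order. Appendix A contains the proof of the local estimate stated in Section 1.5.

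### 1.2. Notation

For a matrix $M$, let $|M|:=(M^*M)^{1/2}$, and let $\Lambda^+(M)$ be the sum of its eigenvalues with positive real part. If $B$ is real and antisymmetric, then $\Lambda^+(iB)=\frac12\operatorname{tr}|B|$. Schatten norms are denoted by $\|\cdot\|_p$. For Hermitian $K$ we put $F(K):=-\beta^{-1}\log\operatorname{tr}e^{-\beta K}$, which for $\beta=\infty$ means the lowest eigenvalue.

A *box* $V$ consists of $6k\times\dots\times6k$ unit cells, and $\partial V$ is the set of edges leaving it. The sum of the terms of $H$ supported in $V$ is $H_V$. Constants $C_S$ may depend on $S$ and on fixed parameters, but not on the volume.

For a function $f$ of finitely many unit vectors, $\mathsf T(f)$ is the integral of $f$ against the spin coherent state projections, normalized so that $\mathsf T(1)=1$. The map $\mathsf T$ is completely positive, and it factorizes over disjoint sets of sites. We use three standard facts [Lie73, BMS94].

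- **(T1)** For a unit vector $v$, we have $v\cdot\mathbf S_r=(S+1)\mathsf T(v\cdot\sigma_r)$ and
$$(v\cdot\mathbf S_r)^2=(S+1)\,\mathsf T\big((S+\tfrac32)(v\cdot\sigma_r)^2-\tfrac12\big).$$
- **(T2)** For smooth $f$, we have $[v\cdot\mathbf S_r,\mathsf T(f)]=\mathsf T(Df)$, where $D$ is a first-order differential operator independent of $S$.
- **(T3)** For continuous $f$ and $g$, we have $\|\mathsf T(f)\mathsf T(g)-\mathsf T(fg)\|\to0$ as $S\to\infty$.

Each state $\omega$ defines a probability measure $\mathbb P_\omega$ on configurations by $\int f\,d\mathbb P_\omega:=\omega(\mathsf T(f))$.

### 1.3. Equilibrium states and the zero-point energy

A state is *periodic* if it is invariant under a lattice $\mathbb L$ of translations of finite index. Let $\mathcal E(\omega)$ be its $H$-energy per site, and let $s(\omega)\in[0,\log(2S+1)]$ be its entropy per site. Put $E_0(S):=\min\mathcal E$.

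**Definition 1.1.** For $\beta\in(0,\infty]$, an *equilibrium state* is a periodic state that minimizes $\mathcal E-\beta^{-1}s$.

These are the periodic KMS states or, for $\beta=\infty$, the periodic ground states. The minimum equals $\lim F(H_V)/|V|$. The $\mathbb L$-invariant equilibrium states form a nonempty compact convex set, whose extreme points are $\mathbb L$-ergodic. The same holds for every periodic Hamiltonian of finite range [BR97, Section 6.2].

**Definition 1.2.** The *bracket matrix* of a configuration $\sigma$ is
$$B_{jk}(\sigma):=\sum_r(v_{j,r}\times v_{k,r})\cdot\sigma_r.\tag{1.3}$$
For a translation-invariant probability measure $\mathbb P$, let $\operatorname{Tr}_{\mathbb P}$ denote the expected sum of diagonal entries per site. The *zero-point energy* of $\mathbb P$ is $\mathcal J(\mathbb P):=\frac12\operatorname{Tr}_{\mathbb P}|B|$.

Let $B_V$ be the restriction of $B$ to the indices supported in $V$. The matrix $B$ is bounded and has finite range. Approximating the square root by polynomials therefore gives
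$$\Lambda^+\big(iB_V(\sigma)\big)=\tfrac12\sum_{j\subset V}|B(\sigma)|_{jj}+o(|V|)\qquad\text{uniformly in }\sigma.\tag{1.4}$$

### 1.4. Main results

**Definition 1.3.** A *pattern* $i$ assigns to each site $r$ a finite set $P_{i,r}$ of unit vectors.

- In (K) there are three patterns. Color the hexagons properly with three colors. The edges lying on no hexagon of color $i$ form a perfect matching $\mathcal D_i$. We let $P_{i,r}:=\{\pm n_e\}$, where $e$ is the edge of $\mathcal D_i$ at $r$.
- In (C) there are two patterns, with $P_{i,r}:=\{\pm n_i\}$.
- In (O) there are six patterns, with $P_{i,r}:=\{n(i\pi/3)\}$.

A configuration *follows* pattern $i$ if $\sigma_r\in P_{i,r}$ for all $r$. With $m\in P_{i,r}$, the *order parameter* $O_{i,r}$ is $(m\cdot\mathbf S_r/S)^2$ in (K) and (C), and $m\cdot\mathbf S_r/S$ in (O).

Let $\mathbb L_0$ be the lattice of translations preserving every pattern. It has index 3 in (K) and index 1 otherwise. A *pure phase* is an extreme $\mathbb L$-invariant equilibrium state for some $\mathbb L\subset\mathbb L_0$.

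In the three models respectively, define $\mathcal J_*$ as
$$\frac1{2\sqrt3},\qquad \frac{2\sqrt2}{\pi},\qquad \frac34\int_{[0,2\pi]^2}\sqrt{4-2\cos k_1-2\cos k_2}\;\frac{dk}{(2\pi)^2}.$$

**Theorem 1.4.** *The following hold in each model.*

*(i) Every translation-invariant $\mathbb P$ on $\mathcal Z$ satisfies $\mathcal J(\mathbb P)\ge\mathcal J_*$. If equality holds, then almost every configuration follows a pattern. Equality is attained by the uniform measure on the translates of an $\mathbb L_0$-periodic configuration $\sigma^*$.*

*(ii) $E_0(S)=\mathcal J_*S+o(S)$ as $S\to\infty$.*

*Proof.* Part (i) is Lemmas 2.1 and 2.4. Part (ii) follows from Lemma 3.1 and Proposition 3.3. ∎

The next theorem is our main result.

**Theorem 1.5.** *In each model, for every $\varepsilon\in(0,\frac1{10})$ there are $S_0$ and $\beta_0$ such that the following hold whenever $S\ge S_0$ and $\beta_0S^{-1}\log S\le\beta\le\infty$.*

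*(i) For every equilibrium state $\omega$ and all sites $r,r'$,*
$$\mathbb P_\omega\big(\text{for some }i,\ \operatorname{dist}(\sigma_r,P_{i,r})<\varepsilon\text{ and }\operatorname{dist}(\sigma_{r'},P_{i,r'})<\varepsilon\big)\ge1-\varepsilon.$$

*(ii) For every pure phase $\omega$ there is exactly one $i$ such that $\omega(O_{i,r})\ge1-\varepsilon$ for all $r$. Each $i$ arises from some $\mathbb L_0$-invariant pure phase $\omega_i$.*

*Proof.* See Lemmas 5.3 and 5.4. ∎

**Corollary 1.6.** *Let $S$ and $\beta$ be as in Theorem 1.5, with $S_0$ increased if necessary.*

*(i) In (K), no pure phase is translation invariant. For every edge $e=\{r,r'\}$,*
$$\big|S^{-2}\omega_i\big((n_e\cdot\mathbf S_r)(n_e\cdot\mathbf S_{r'})\big)-\mathbb 1_{\{e\in\mathcal D_i\}}\big|\le2\varepsilon.$$

*(ii) In (C), multiply the two couplings in (1.1) by $1+\lambda$ and $1-\lambda$. The free energy per site, which is the ground state energy if $\beta=\infty$, is not differentiable at $\lambda=0$.*

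*(iii) In (O), there are at least six pure phases, each with magnetization at least $(1-\varepsilon)S$.*

*Proof.* Part (iii) restates Theorem 1.5(ii). The first claim in (i) holds because translations outside $\mathbb L_0$ permute the patterns cyclically.

Next, $\mathcal E(\omega_i)\le E_0(S)+\beta^{-1}\log(2S+1)=O(S)$, so $\omega_i(A_e^2)=O(S)$ for every edge. We have
$$(n_e\cdot\mathbf S_r)(n_e\cdot\mathbf S_{r'})=\tfrac12(n_e\cdot\mathbf S_r)^2+\tfrac12(n_e\cdot\mathbf S_{r'})^2-A_e^2.$$
In (K) and (C), the vector $n_e$ is either parallel or orthogonal to $P_{i,r}$. By Theorem 1.5(ii) and $|\mathbf S_r|^2=S(S+1)$, the left side has expectation within $2\varepsilon S^2$ of $S^2$ or of $0$, respectively. This proves (i).

In (C), using $\omega_1$ and $\omega_2$ as trial states shows that the free energy is at most its value at $\lambda=0$ minus $(1-4\varepsilon)S^2|\lambda|$. This proves (ii). ∎

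**Example 1.7.** In (K), take a perfect matching and let each spin equal the vector $n_e$ of its matched edge. This configuration lies in $\mathcal Z$. If the unmatched edges form infinite paths, the zero-point energy is $1/\pi\approx0.318$. If they form hexagons, it is $1/(2\sqrt3)\approx0.289$. Thus the order in Corollary 1.6(i) rests on an energy difference of about $0.03\,S$ per site, in a Hamiltonian of size $S^2$.

### 1.5. A property of sums of squares

The following result plays the role of the linear-quadratic theorem of [ABB18]. It is a form of Melin's inequality [Mel71], and more general versions for Toeplitz operators are in [Del20]. A short proof is given in Appendix A.

**Theorem 1.8.** *On a fixed finite set of sites, consider finitely many operators $A_j=\sum_rv_{j,r}\cdot\mathbf S_r-Sc_j$ with real coefficients. Put $a_j(\sigma):=\sum_rv_{j,r}\cdot\sigma_r-c_j$ and $K:=\sum_jA_j^2$, and define $B$ by (1.3).*

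*(a) Let $\omega_n$ be states with spins $S_n\to\infty$. Suppose that $\omega_n(K)=O(S_n)$ and that $\mathbb P_{\omega_n}\to\mathbb P$ weakly. Then all $a_j$ vanish $\mathbb P$-almost surely, and*
$$\liminf_{n\to\infty}S_n^{-1}\omega_n(K)\ge\int\Lambda^+(iB)\,d\mathbb P.$$

*(b) If $a_j(\sigma^*)=0$ for all $j$, then $\limsup_{S\to\infty}S^{-1}\min\operatorname{spec}K\le\Lambda^+(iB(\sigma^*))$.*

## 2. Minimizers of the zero-point energy

### 2.1. The Kitaev model

The next proof uses a fourth-moment bound of a kind familiar from the theory of graph energy.

**Lemma 2.1.** *Theorem 1.4(i) holds in (K).*

*Proof.* For $\sigma\in\mathcal Z$, the number $w_e:=(n_e\cdot\sigma_r)^2$ is the same at both ends of $e$. The three values at each site sum to 1. If $e,f,g$ are the edges at $r$, then
$$B_{ef}=\tfrac12(n_e\times n_f)\cdot\sigma_r,\qquad B_{ef}^2=\tfrac14w_g.$$
All other entries of $B$ vanish. In particular, $\sum_fB_{ef}^2=\frac12(1-w_e)$.

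Write $\sum'_e$ for the expected sum over edges per site. Thus $\sum'_e1=\frac32$ and $\sum'_ew_e=\frac12$, which gives $\operatorname{Tr}_{\mathbb P}|B|^2=\frac12$.

The line graph of the honeycomb lattice has no 4-cycles, so every closed walk of length four backtracks. Hence
$$\begin{aligned}\operatorname{Tr}_{\mathbb P}|B|^4&=\sum\nolimits'_e\Big[2\Big(\sum_fB_{ef}^2\Big)^2-\sum_fB_{ef}^4\Big]\\&=\sum\nolimits'_e\big[\tfrac12(1-w_e)^2-\tfrac14w_e^2\big]=\tfrac38-\tfrac14\sum\nolimits'_ew_e(1-w_e).\end{aligned}$$
Let $c:=\sqrt3/2$. For $x\ge0$,
$$x=\frac{3x^2}{2c}-\frac{x^4}{2c^3}+R(x),\qquad R(x):=\frac{x(x-c)^2(x+2c)}{2c^3}\ge0.$$
Applying this identity to $|B|$ yields
$$2\mathcal J(\mathbb P)=\frac1{\sqrt3}+\frac1{8c^3}\sum\nolimits'_ew_e(1-w_e)+\operatorname{Tr}_{\mathbb P}R(|B|).\tag{2.1}$$
This proves the lower bound.

Suppose equality holds. Then, almost surely, the edges with $w_e=1$ form a perfect matching. Also $R(|B|)=0$, which means $B^3=-\frac34B$.

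The unmatched edges form disjoint cycles and infinite paths. We have $B_{ef}=\pm\frac12$ if $e$ and $f$ are consecutive on one of these, and $B_{ef}=0$ otherwise. Let $e_0,\dots,e_3$ be consecutive on a component of length greater than six. Then $(B^3)_{e_0e_3}=\pm\frac18$, while $B_{e_0e_3}=0$, a contradiction.

So the components are hexagons, and they partition the sites. If a hexagon occurs, then the far end of each edge leaving it must be covered by the neighboring hexagon of the same color. Hence all hexagons of one color $i$ occur, and $\sigma$ follows pattern $i$.

Finally, let $\sigma^*_r=n_e$, where $e\in\mathcal D_1$ is the edge at $r$. Number the edges of each hexagon of color 1 so that their labels read $x,y,z,x,y,z$. Then $B_{e_ke_{k+1}}=\frac12$, and the eigenvalues of this block are $i\sin(\pi l/3)$, $0\le l\le5$. The last two terms of (2.1) therefore vanish. ∎

### 2.2. The compass and 120° models

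Here $\sigma\in\mathcal Z$ means that $\sigma_r=n(\theta_r)$, with $\cos(\theta_r-\phi_\alpha)$ constant along every line in direction $\alpha$. The only nonzero brackets are those between a site and an edge at that site:
$$B_{re}=\pm\tfrac{\sqrt d}2\sin(\theta_r-\phi_\alpha).$$

Let $L_\alpha$ be the nonnegative discrete Laplacian in direction $\alpha$, and let $D_\alpha$ be multiplication by $\sin(\theta_r-\phi_\alpha)$. If $M$ is the site–edge block of $B_V$, then $\Lambda^+(iB_V)=\operatorname{tr}\sqrt{MM^{\mathsf T}}$. Away from the boundary, $MM^{\mathsf T}$ agrees with $\frac d4\mathcal L$, where $\mathcal L:=\sum_\alpha D_\alpha L_\alpha D_\alpha$. Polynomial approximation, as in (1.4), gives
$$\mathcal J(\mathbb P)=\frac{\sqrt d}2\int\sqrt{\mathcal L}(0,0)\,d\mathbb P,\qquad \sqrt{\mathcal L}(0,0)=\frac1{2\sqrt\pi}\int_0^\infty\frac{1-e^{-t\mathcal L}(0,0)}{t^{3/2}}\,dt.\tag{2.2}$$

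The return probability of the one-dimensional walk is
$$p(t):=\frac1{2\pi}\int_0^{2\pi}e^{-t(2-2\cos k)}\,dk=e^{-2t}I_0(2t).$$

**Lemma 2.2.** *On $(0,\infty)$ we have $(\log p)''>0$ and $(\log p)'''<0$.*

*Proof.* Let $y:=I_0'/I_0$. Then $y(0)=0$, and $y'>0$ because $y'$ is a variance. Bessel's equation reads $xy'=x-y-xy^2$. Differentiating it twice gives
$$(x^3I_0^2\,y'')'=-x^2I_0^2\,(4yy'+2xy'^2)<0.$$
Hence $y''<0$ on $(0,\infty)$. ∎

The next lemma goes back to [BCN05]. We include a proof for the infinite lattice.

**Lemma 2.3.** *In (O), every $\sigma\in\mathcal Z$ has the form $\theta_r=\phi_\alpha+\epsilon(r_\alpha)\psi$, for some direction $\alpha$, angle $\psi$ and signs $\epsilon:\mathbb Z\to\{\pm1\}$.*

*Proof.* Across an edge in direction $\alpha$, the angle is either unchanged or reflected by $\rho_\alpha:\theta\mapsto2\phi_\alpha-\theta$. The reflections $\rho_\alpha$ generate a group of order six.

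Suppose first that $\theta_0\notin\frac\pi3\mathbb Z$. The group then acts freely on the orbit of $\theta_0$. Mark the edges across which the angle changes. The product of the marked reflections around a plaquette is the identity. Since $\rho_\alpha\rho_{\alpha'}$ has order three for $\alpha\ne\alpha'$, a plaquette has either no marked edge or exactly two opposite ones. The marked edges thus form complete planar sheets, and two sheets cannot cross. This gives the stated form.

In the remaining case, after replacing $\sigma$ by $-\sigma$ if necessary, all angles lie in $\{\phi_1,\phi_2,\phi_3\}$. The sites with angle $\phi_\alpha$ form a union of lines in direction $\alpha$.

Suppose that lines $(*,y_1,z_1)$, $(x_2,*,z_2)$ and $(x_3,y_3,*)$ of all three kinds occur. Each of the three lines through $(x_3,y_1,z_2)$ meets one of them of a different direction, so this site can carry none of the three angles. Hence some $\phi_\alpha$ is absent. In a plane orthogonal to direction $\alpha$, lines of the two other directions intersect, so the angle is constant on that plane. It equals $\phi_\alpha\pm2\pi/3$. ∎

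**Lemma 2.4.** *Theorem 1.4(i) holds in (C) and (O), with $\sigma^*\equiv n_1$.*

*Proof.* By (2.2), it suffices to show that for every $t>0$ the quantity $e^{-t\mathcal L}(0,0)$ is maximal on $\mathcal Z$ exactly at the configurations that follow a pattern. The value $\mathcal J_*$ is then obtained from $\sigma^*$ by Fourier transform.

In (C), $\sin\theta_r$ depends only on $r_1$, and $\cos\theta_r$ depends only on $r_2$. Hence $q:=\sin^2\theta_r$ is constant. Conjugation by a diagonal matrix of signs turns $\mathcal L$ into $qL_1+(1-q)L_2$. By strict log-convexity,
$$e^{-t\mathcal L}(0,0)=p(tq)\,p(t(1-q))\le p(t),$$
with equality exactly when $q\in\{0,1\}$.

In (O), we may take $\alpha=1$ in Lemma 2.3, by symmetry. Put $q_\gamma:=\sin^2(\psi-\phi_\gamma)$. Conjugation by $\epsilon(r_1)$ turns $\mathcal L$ into
$$q_1L_1+b_2(r_1)L_2+b_3(r_1)L_3,$$
where $(b_2,b_3)$ equals $(q_2,q_3)$ or $(q_3,q_2)$ according to the sign $\epsilon(r_1)$.

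Let $\xi$ be the walk on $\mathbb Z$ started at 0 and generated by $-q_1L_1$. Take the Fourier transform in $(r_2,r_3)$ and apply the Feynman–Kac formula. This gives
$$e^{-t\mathcal L}(0,0)=\mathbb E\Big[\mathbb 1_{\{\xi_t=0\}}\;p\Big(\int_0^tb_2(\xi_s)\,ds\Big)\,p\Big(\int_0^tb_3(\xi_s)\,ds\Big)\Big]\le\prod_{\gamma=1}^3p(tq_\gamma).\tag{2.3}$$
The inequality is log-convexity again. It is strict if $q_1>0$, $q_2\ne q_3$ and $\epsilon$ is not constant.

For every $\psi$ we have $\sum_\gamma q_\gamma=\frac32$ and $\sum_\gamma q_\gamma^2=\frac98$. Let $Q$ be the quadratic polynomial that interpolates $\log p(tx)$ at $x=0$ and, doubly, at $x=\frac34$. Then $\sum_\gamma Q(q_\gamma)$ does not depend on $\psi$.

By Lemma 2.2, the interpolation remainder $\log p(tx)-Q(x)$ is a negative multiple of $x(x-\frac34)^2$. Therefore
$$\prod_\gamma p(tq_\gamma)\le p(3t/4)^2,$$
with equality exactly when $\psi\in\frac\pi3\mathbb Z$.

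If $\psi\in\pi\mathbb Z$, the configuration is constant. For the other multiples of $\pi/3$ we have $q_1>0$ and $q_2\ne q_3$, so equality in (2.3) forces $\epsilon$ to be constant. ∎

## 3. Concentration of states of low energy

**Lemma 3.1.** $\limsup_{S\to\infty}E_0(S)/S\le\mathcal J_*$.

*Proof.* Tile $\mathbb G$ by translates of a box $V$, and put $A_{j,r}:=v_{j,r}\cdot(\mathbf S_r-S\sigma^*_r)$. Since $a_j(\sigma^*)=0$, an edge $e=\{r,r'\}$ joining two boxes satisfies
$$A_e^2\le2A_{e,r}^2+2A_{e,r'}^2.$$
So $H$ is bounded above by a sum of translates of an operator $K$ on $V$, to which Theorem 1.8(b) applies.

The bracket matrix of $K$ differs from $B_V$ in $O(|\partial V|)$ bounded entries. This changes its trace norm by $O(|\partial V|)$. Take the product of ground states of $K$ as a trial state. Let $S\to\infty$, and then let $V$ grow, using (1.4). ∎

**Definition 3.2.** A *mirror* is the hyperplane that bisects an edge perpendicularly.

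In (C) and (O), keeping every second mirror in each direction tiles space by cubes with $2^d$ sites. In (K), the mirrors form a triangular grid, and doubling its mesh tiles the plane by triangles that contain one site and its three neighbors. We call these sets of sites *cells*. There are at most eight such *tilings*, and every edge lies in a cell of one of them.

Fix $\delta\in(0,\frac1{10})$. A site $r$ has *type* $i$ if $\operatorname{dist}(\sigma_r,P_{i,r})<\delta$. A site has at most one type. A cell is *bad* if its sites have no common type.

Let $\chi$ be smooth, with values in $[0,1]$, equal to 1 near 0 and to 0 on $[\delta,\infty)$. For a cell $c$ and a set $Y$ of cells of one tiling, put
$$g_c:=1-\sum_i\prod_{r\in c}\chi\big(\operatorname{dist}(\sigma_r,P_{i,r})\big),\qquad G_Y:=\sum_{c\in Y}\mathsf T(g_c).$$

The function $g_c$ is smooth, takes values in $[0,1]$, and is covariant under translations. It equals 1 if $c$ is bad, and it vanishes on configurations that follow a pattern. The summands of $G_Y$ commute, because the cells of a tiling are disjoint.

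**Proposition 3.3.** *We have $\liminf_{S\to\infty}E_0(S)/S\ge\mathcal J_*$. Moreover, there is $\eta>0$ such that the following holds for all large $S$. If a periodic state satisfies $\mathcal E(\omega)\le(\mathcal J_*+\eta)S$, then the mean of $\omega(\mathsf T(g_c))$ over the cells of any tiling is at most $\frac14$.*

*Proof.* Let $\omega_n$ be periodic states with $S_n\to\infty$ and $\mathcal E(\omega_n)/S_n\to\ell\le\mathcal J_*$. It suffices to show that $\ell=\mathcal J_*$ and that the mean of $\omega_n(\mathsf T(g_c))$ over the cells of all tilings tends to zero.

Averaging over translations changes neither quantity. So we may assume that each $\omega_n$ is translation invariant. Passing to a subsequence, we may also assume that $\mathbb P_{\omega_n}\to\mathbb P$.

The terms of $H$ are nonnegative, so $\omega_n(H_V)\le|V|\,\mathcal E(\omega_n)$ for every box $V$. By Theorem 1.8(a), $\mathbb P$ is carried by $\mathcal Z$, and
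$$\int\Lambda^+(iB_V)\,d\mathbb P\le\ell\,|V|.$$
By (1.4), $\mathcal J(\mathbb P)\le\ell$. Theorem 1.4(i) now gives $\ell=\mathcal J_*$ and $\int g_c\,d\mathbb P=0$ for every cell. ∎

From now on we put $h:=\eta S/3$. We assume that $S$ is large and that
$$\beta\ge h^{-1}\log(2S+1).\tag{3.1}$$
This holds under the hypothesis of Theorem 1.5 with $\beta_0=6/\eta$.

## 4. Reflections and the response to local fields

Fix a tiling. For a periodic set $Y$ of its cells, let $\varrho(Y)$ be the fraction of cells that belong to $Y$. Let $\varphi(Y)$ be the free energy per site of $H$ minus that of $H-hG_Y$. We write $\varphi_{\rm all}$ when $Y$ contains every cell.

The next lemma is a chessboard estimate in the sense of [FL78, FILS78]; see [FILS80] for hexagonal lattices. A honeycomb torus cannot be split by reflection in all three directions. We therefore work with free energies per site, which lets us change the torus between reflections.

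**Lemma 4.1.** *For every periodic $Y$, we have $\varphi(Y)\le\varrho(Y)\,\varphi_{\rm all}$.*

*Proof.* We may assume $\beta<\infty$, since the case $\beta=\infty$ follows in the limit.

*Step 1: reflection positivity.* To each mirror associate an orthogonal map $R$ of spin space with determinant $-1$. In (C) and (O), $R$ reverses the $y$-component. In (K), $R$ exchanges the two components other than the one carried by the bisected edges.

The map $\mathbf S\mapsto R\mathbf S$ is implemented by an antiunitary operator, namely time reversal followed by a rotation. Combine it with the spatial reflection to obtain an antiunitary map $\Theta$. Then $\Theta$ preserves (1.1).

It also preserves each pattern. In (K), this is because a mirror passes through hexagon centers and respects their coloring. Hence $\Theta$ maps $\mathsf T(g_c)$ to the corresponding operator of the reflected cell.

Take one family of parallel mirrors of the tiling. Take a large rectangular torus, compatible with the periods of $Y$, which these mirrors cut into $2n$ slabs. Let $Z(Y)$ be the partition function of $H-hG_Y$ on this torus.

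Two opposite mirrors split the torus into halves. Every term of (1.1) joining the halves has the form $-C\,\Theta C\Theta^{-1}$, with $C=n_e\cdot\mathbf S_r$. The Trotter formula and the Cauchy–Schwarz inequality give, as in [DLS78],
$$Z(Y)^2\le Z(Y^+)\,Z(Y^-).\tag{4.1}$$
Here $Y^\pm$ is obtained by keeping one half of $Y$ and reflecting it.

*Step 2: one direction.* For a slab $\Sigma$, let $Y^\Sigma$ be the extension of $Y\cap\Sigma$ to all slabs by repeated reflection. Consider the ratio
$$Z(Y)\Big/\prod_\Sigma Z(Y^\Sigma)^{1/2n}$$
over all sets of cells of the torus.

By (4.1), if $Y$ maximizes this ratio, then so do $Y^\pm$. Reflecting at the end of a run of slabs that are mirror images of each other doubles the run, until it fills the torus. So the maximum is attained at a set of the form $Y^\Sigma$, and it equals 1.

Let the torus grow, and put $\Delta(Y):=\varphi(Y)-\varrho(Y)\varphi_{\rm all}$. The mean of $\varrho(Y^\Sigma)$ over $\Sigma$ is $\varrho(Y)$, so we obtain
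$$\Delta(Y)\le\max_\Sigma\Delta(Y^\Sigma).\tag{4.2}$$

*Step 3: iteration.* In (C) and (O), apply (4.2) once in each direction. The resulting set is empty or contains every cell, so $\Delta(Y)\le0$.

In (K), suppose the slabs are horizontal. Whether a triangle belongs to $Y^\Sigma$ depends only on the abscissa of its center. Thus $Y^\Sigma$ is described by a periodic binary word $(y_l)$, read along $\Sigma$.

Now walk along a slab of another direction. One alternately crosses a horizontal side, which preserves the abscissa, and a slanted side, which advances $l$ by one. The word read along this slab is therefore $\dots y_l\,y_l\,y_{l+1}\,y_{l+1}\dots$, up to reversal.

Apply (4.2) another $k$ times, changing direction each time. This gives $\Delta(Y)\le\Delta(Y')$, where the word of $Y'$ consists of constant blocks of length $2^k$. The plane is then divided into congruent parallel bands of width of order $2^k$, each contained in $Y'$ or disjoint from it.

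Delete the terms that join different bands, both for $Y'$ and for the two homogeneous systems. This changes each free energy per site by at most $C_S2^{-k}$. After the deletion, the free energy for $Y'$ is exactly the weighted mean of the other two. Hence $\Delta(Y)\le C_S2^{-k}$, and we let $k\to\infty$. ∎

**Corollary 4.2.** *For every box $V$ and every set $Y$ of cells of the tiling that lie in $V$,*
$$F(H_V-hG_Y)\ge F(H_V)-\tfrac14h|Y|-C_S|\partial V|.$$

*Proof.* Let $\omega'$ be an equilibrium state of the Hamiltonian in which every cell is perturbed. Compare it with a state of minimal $H$-energy. By Lemma 3.1 and (3.1),
$$\mathcal E(\omega')\le E_0(S)+h+\beta^{-1}\log(2S+1)\le(\mathcal J_*+\eta)S.$$
So Proposition 3.3 applies to $\omega'$. Using $\omega'$ as a trial state for $H$ gives $\varphi_{\rm all}\le h/(4|c|)$, where $|c|$ is the number of sites in a cell.

Extend $Y$ periodically with period $V$. The extension has density $|c||Y|/|V|$. Apply Lemma 4.1, and delete the terms that join different translates of $V$. This costs at most $C_S|\partial V|$ per box. ∎

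## 5. Exponential bounds and long-range order

The Golden–Thompson inequality and its non-Hermitian companion hold for all $p\in[1,\infty]$ [Bha97, Section IX.3]:
$$\|e^{K+K'}\|_p\le\|e^Ke^{K'}\|_p,\qquad\|e^W\|_p\le\|e^{\operatorname{Re}W}\|_p.\tag{5.1}$$
Here $K$ and $K'$ are Hermitian, $W$ is arbitrary, and $\operatorname{Re}W:=(W+W^*)/2$.

We need a converse to the first inequality. It rests on the double commutator bound used in Agmon estimates.

**Lemma 5.1.** *For each $u>0$ there is $\kappa(S)=o(S)$ such that*
$$\|e^{uG_Y}e^{-bH_V}\|_p\le e^{b\kappa(S)|Y|}\,\|e^{uG_Y-bH_V}\|_p$$
*for all $b>0$, all $p\in[1,\infty]$, all boxes $V$ and all sets $Y$ of cells of one tiling in $V$.*

*Proof.* Fix a term $A=A_j$. Let $G$ be the sum of the at most two summands of $G_Y$ whose cells meet its support. Then $0\le G\le2$, and $e^{vG_Y}A^2e^{-vG_Y}=e^{vG}A^2e^{-vG}$.

By (T2), $[G,A]=\mathsf T(f)$ for one of finitely many smooth functions $f$, up to translation. By (T3), $\|[G,[G,A]]\|\to0$. Since $\|A\|=O(S)$,
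$$[G,[G,A^2]]=2[G,A]^2+A\,[G,[G,A]]+[G,[G,A]]\,A$$
has norm $o(S)$.

The operator $\operatorname{Re}(e^{vG}A^2e^{-vG})$ is an even function of $v$. By Taylor's formula, for $0\le v\le u$ it differs from $A^2$ by at most $u^2e^{2u}\,o(S)$ in norm. Only $O(|Y|)$ terms meet $Y$, so
$$\operatorname{Re}\big(e^{vG_Y}H_Ve^{-vG_Y}\big)\ge H_V-\kappa(S)|Y|.\tag{5.2}$$

The operator $U(t):=e^{tuG_Y}e^{-tbH_V}$ solves $U'=WU$, where
$$W(t):=uG_Y-b\,e^{tuG_Y}H_Ve^{-tuG_Y}.$$
Thus $U(1)$ is the limit of the ordered products of the operators $e^{W(k/n)/n}$, $1\le k\le n$.

By Hölder's inequality and (5.1), such a product has $p$-norm at most
$$\prod_{k=1}^n\big\|e^{W(k/n)/n}\big\|_{np}\le\prod_{k=1}^n\big\|e^{\operatorname{Re}W(k/n)}\big\|_p^{1/n}.$$
Now apply (5.2) and the monotonicity of eigenvalues. ∎

The next proof turns a bound with a surface error into a local bound by using many copies of one observable. A related passage from chessboard estimates to all translation-invariant states appears in [BK06].

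**Proposition 5.2.** *Fix $u>0$. If $S$ is large and (3.1) holds, then every equilibrium state $\omega$ and every finite set $X$ of cells of one tiling satisfy*
$$\omega(e^{uG_X})\le e^{u|X|/2},\qquad \mathbb P_\omega(\text{all cells of }X\text{ are bad})\le(2e^{-u/2})^{|X|}.$$

*Proof.* Put $b:=u/h$ and $p:=\beta/b$. For large $S$ we have $p\ge1$ by (3.1), and $\kappa(S)\le h/4$. Note that $\|e^{-bK}\|_p=e^{-bF(K)}$ for Hermitian $K$, also when $\beta=\infty$. Lemma 5.1 and Corollary 4.2 therefore give
$$\|e^{uG_Y}e^{-bH_V}\|_p\le\exp\big(\tfrac12u|Y|+C_S|\partial V|-bF(H_V)\big).\tag{5.3}$$

Choose a lattice of periods of $\omega$ that preserves the tiling and moves $X$ to pairwise disjoint sets. Let $X_1,\dots,X_N$ be the translates of $X$ that lie in $V$. Then $N/|V|$ has a positive limit as $V$ grows. For $t>0$, put
$$\Phi:=\sum_{k=1}^N\log\big(1+te^{uG_{X_k}}\big).$$
All these operators commute, so
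$$e^\Phi=\sum_{I\subset\{1,\dots,N\}}t^{|I|}\exp\Big(u\sum_{k\in I}G_{X_k}\Big).$$
By (5.1), the triangle inequality and (5.3),
$$e^{-bF(H_V-\Phi/b)}\le\|e^\Phi e^{-bH_V}\|_p\le\big(1+te^{u|X|/2}\big)^N\,e^{C_S|\partial V|-bF(H_V)}.$$

On the other hand, the restriction of $\omega$ to $V$ is a trial state for $H_V-\Phi/b$. Since $\omega$ is an equilibrium state,
$$F(H_V-\Phi/b)\le F(H_V)-\omega(\Phi)/b+o(|V|).$$
Combine the last two displays, divide by $N$ and let $V$ grow. We obtain
$$\omega\big(\log(1+te^{uG_X})\big)\le\log\big(1+te^{u|X|/2}\big).$$
Dividing by $t$ and letting $t\searrow0$ proves the first bound.

By (T3), $\|\mathsf T(e^{ug_c})-e^{u\mathsf T(g_c)}\|\le1$ for large $S$. Since $e^{u\mathsf T(g_c)}\ge1$, it follows that
$$\mathsf T(\mathbb 1_{\{c\text{ bad}\}})\le e^{-u}\,\mathsf T(e^{ug_c})\le2e^{-u}e^{u\mathsf T(g_c)}.$$
These are inequalities between nonnegative operators on different tensor factors, so they can be multiplied over $c\in X$. This gives the second bound. ∎

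**Lemma 5.3.** *If $S$ is large and (3.1) holds, then for every equilibrium state, any two sites have a common type with probability at least $1-\delta$. In particular, Theorem 1.5(i) holds.*

*Proof.* Call an edge bad if its ends have no common type. Assign to each edge a cell that contains it. The cell of a bad edge is bad.

A cell contains at most 12 edges, and there are at most 8 tilings. So any $n$ edges are assigned at least $n/96$ distinct cells of one tiling. Put $\rho:=(2e^{-u/2})^{1/96}$, with $u$ so large that $\rho<1$. By Proposition 5.2, the $n$ edges are all bad with probability at most $\rho^n$.

We conclude with the Peierls argument. Suppose that $r$ and $r'$ have no common type. If $r$ has no type, then the edges at $r$ are bad, which has probability at most $\rho$.

Otherwise, consider the edges leaving the set of sites that have the type of $r$. They are all bad, and they contain a minimal cutset separating $r$ from $r'$. Such a cutset is connected in the dual lattice. Either it is infinite, or it surrounds $r$ or $r'$.

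There are at most $C^n$ dually connected sets of $n$ edges that contain a given edge or surround a given site, where $C$ depends only on the lattice. If $C\rho<1$, an infinite cutset has probability zero. The total probability is then at most $\rho+2\sum_{n\ge1}(C\rho)^n$. Choose $u$ so that this is at most $\delta$, and then take $S$ large. ∎

**Lemma 5.4.** *Theorem 1.5(ii) holds.*

*Proof.* Take $\delta=\varepsilon/8$. Let $\omega$ be a pure phase, ergodic for $\mathbb L\subset\mathbb L_0$, and let $\pi_i(r)$ be the probability that $r$ has type $i$.

Apply Lemma 5.3 to $r$ and $r'+a$, and average over $a\in\mathbb L$. Ergodicity and the factorization of $\mathsf T$ give
$$\sum_i\pi_i(r)\,\pi_i(r')\ge1-\delta\qquad\text{for all }r,r'.$$
Taking $r'=r$ shows that $\pi_i(r)\ge1-\delta$ for some $i$. This $i$ does not depend on $r$, since otherwise the sum would be at most $2\delta$ for some pair of sites.

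By (T1), $\omega(O_{i,r})\ge1-3\delta-O(1/S)\ge1-\varepsilon$ for large $S$. No second index can satisfy this bound. In (K) and (C), the reason is that $\sum_iO_{i,r}\le1+1/S$. In (O), it is that $1-\varepsilon>\cos(\pi/6)$.

Finally, an $\mathbb L_0$-invariant pure phase exists, and the symmetries of (1.1) act transitively on the patterns. In (K), these symmetries are the translations. In (C), we exchange the two lattice axes together with $n_1$ and $n_2$. In (O), we use the cyclic permutation of the axes combined with a spin rotation by $2\pi/3$ about $\hat y$, and the spin rotation by $\pi$ about $\hat y$. ∎

## 6. Concluding remarks

The threshold $S_0$ comes from a compactness argument and is not explicit. Nothing is proved here about small spins, and for $S=1/2$ the Kitaev ground state is not dimerized [Kit06]. In (C) and (O), the range $S^{-3/2}\ll\beta\ll S^{-1}\log S$, between [BCS07] and Theorem 1.5, remains open.

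In (K), our patterns fix the axis of each spin but not its sign. According to [RSP18], the signs form a $\mathbb Z_2$ spin liquid on top of the dimer crystal. That prediction concerns energies far below the order $S$ considered here.

Reflection positivity is used only in Lemma 4.1. To apply the method to a model without it, such as the $J_1$–$J_2$ Heisenberg antiferromagnet in its collinear regime, one would need another proof of Corollary 4.2.

## Appendix A. Proof of Theorem 1.8

*Part (a).* By (T1) and (T3), $\|S^{-2}A_j^2-\mathsf T(a_j^2)\|\to0$. Since $\omega_n(A_j^2)=O(S_n)$, we obtain $\int a_j^2\,d\mathbb P=0$.

For $\gamma>0$, put $N:=-B(B^{\mathsf T}B+\gamma^2)^{-1/2}$. This is a smooth function of $\sigma$, whose values are real antisymmetric matrices of norm at most 1. Hence $1-iN\ge0$. Complete positivity of $\mathsf T$ gives
$$\sum_{j,k}A_j\big(\delta_{jk}-i\mathsf T(N_{jk})\big)A_k\ge0.$$
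This is the completion of the square.

By (T1), $[A_j,A_k]=i(S+1)\mathsf T(B_{jk})$. Move $A_j$ past $\mathsf T(N_{jk})$ and use the antisymmetry of $N$. We obtain
$$K\ge-\frac{S+1}2\sum_{j,k}\mathsf T(N_{jk})\mathsf T(B_{jk})+i\sum_{j,k}[A_j,\mathsf T(N_{jk})]\,A_k.$$
By (T2), the commutators in the last sum are bounded uniformly in $S$. By the Cauchy–Schwarz inequality, that sum has expectation $O(\sqrt{S_n})$. Therefore, by (T3),
$$\liminf_{n\to\infty}S_n^{-1}\omega_n(K)\ge\frac12\int\operatorname{tr}\big(|B|^2(|B|^2+\gamma^2)^{-1/2}\big)\,d\mathbb P.$$
Let $\gamma\searrow0$.

*Part (b).* Since $a_j(\sigma^*)=0$, we have $A_j=\sum_rv_{j,r}\cdot(\mathbf S_r-S\sigma_r^*)$. Use the Holstein–Primakoff representation at each site, with quantization axis $\sigma^*_r$.

On any fixed vector with finitely many bosons, $S^{-1/2}A_j$ converges to an operator $\hat a_j$. This operator is real linear in the position and momentum operators, and $[\hat a_j,\hat a_k]=iB_{jk}(\sigma^*)$. Such vectors are dense in Schwartz space, so
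$$\limsup_{S\to\infty}S^{-1}\min\operatorname{spec}K\le\inf\operatorname{spec}\sum_j\hat a_j^2.$$

An orthogonal change of the index $j$ preserves $\sum_j\hat a_j^2$, and brings $B(\sigma^*)$ to $2\times2$ block form. Thus
$$\sum_j\hat a_j^2=\sum_k\lambda_k(Q_k^2+P_k^2)+\sum_lz_l^2.$$
Here the $\lambda_k$ are the positive eigenvalues of $iB(\sigma^*)$, and the $(Q_k,P_k)$ are independent canonical pairs. The $z_l$ commute with each other and with these pairs.

After a linear symplectic change of variables, the $z_l$ are linear combinations of the position operators of the remaining modes. The infimum of the spectrum is therefore $\sum_k\lambda_k=\Lambda^+(iB(\sigma^*))$. ∎

## References

[ABB18] A. Arapostathis, A. Biswas and V. S. Borkar. Controlled equilibrium selection in stochastically perturbed dynamics. *Ann. Probab.* 46 (2018).

[BSS08] G. Baskaran, D. Sen and R. Shankar. Spin-S Kitaev model: classical ground states, order from disorder, and exact correlation functions. *Phys. Rev. B* 78 (2008), 115116.

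[Bha97] R. Bhatia. *Matrix Analysis*. Springer, 1997.

[BCK04] M. Biskup, L. Chayes and S. A. Kivelson. Order by disorder, without order, in a two-dimensional spin system with O(2) symmetry. *Ann. Henri Poincaré* 5 (2004).

[BCN05] M. Biskup, L. Chayes and Z. Nussinov. Orbital ordering in transition-metal compounds: I. The 120-degree model. *Comm. Math. Phys.* 255 (2005).

[BCS07] M. Biskup, L. Chayes and S. Starr. Quantum spin systems at positive temperature. *Comm. Math. Phys.* 269 (2007).

[BK06] M. Biskup and R. Kotecký. Forbidden gap argument for phase transitions proved by means of chessboard estimates. *Comm. Math. Phys.* 264 (2006).

[BMS94] M. Bordemann, E. Meinrenken and M. Schlichenmaier. Toeplitz quantization of Kähler manifolds and gl(N), N→∞ limits. *Comm. Math. Phys.* 165 (1994).

[BR97] O. Bratteli and D. W. Robinson. *Operator Algebras and Quantum Statistical Mechanics 2*, 2nd ed. Springer, 1997.

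[CRD10] S. Chandra, K. Ramola and D. Dhar. Classical Heisenberg spins on a hexagonal lattice with Kitaev couplings. *Phys. Rev. E* 82 (2010), 031113.

[DFFR96] N. Datta, R. Fernández, J. Fröhlich and L. Rey-Bellet. Low-temperature phase diagrams of quantum lattice systems. II. *Helv. Phys. Acta* 69 (1996).

[Del20] A. Deleporte. Low-energy spectrum of Toeplitz operators with a miniwell. *Comm. Math. Phys.* 378 (2020).

[DBM05] J. Dorier, F. Becca and F. Mila. Quantum compass model on the square lattice. *Phys. Rev. B* 72 (2005), 024448.

[DLS78] F. J. Dyson, E. H. Lieb and B. Simon. Phase transitions in quantum spin systems with isotropic and nonisotropic interactions. *J. Stat. Phys.* 18 (1978).

[FILS78] J. Fröhlich, R. Israel, E. H. Lieb and B. Simon. Phase transitions and reflection positivity. I. *Comm. Math. Phys.* 62 (1978).

[FILS80] J. Fröhlich, R. Israel, E. H. Lieb and B. Simon. Phase transitions and reflection positivity. II. *J. Stat. Phys.* 22 (1980).

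[FL78] J. Fröhlich and E. H. Lieb. Phase transitions in anisotropic lattice spin systems. *Comm. Math. Phys.* 60 (1978).

[Hen89] C. L. Henley. Ordering due to disorder in a frustrated vector antiferromagnet. *Phys. Rev. Lett.* 62 (1989), 2056.

[Kit06] A. Kitaev. Anyons in an exactly solved model and beyond. *Ann. Physics* 321 (2006).

[Lie73] E. H. Lieb. The classical limit of quantum spin systems. *Comm. Math. Phys.* 31 (1973).

[Mel71] A. Melin. Lower bounds for pseudo-differential operators. *Ark. Mat.* 9 (1971).

[NB15] Z. Nussinov and J. van den Brink. Compass models: theory and physical motivations. *Rev. Mod. Phys.* 87 (2015).

[ODV09] R. Orús, A. C. Doherty and G. Vidal. First order phase transition in the anisotropic quantum orbital compass model. *Phys. Rev. Lett.* 102 (2009), 077203.

[RSP18] I. Rousochatzakis, Y. Sizyuk and N. B. Perkins. Quantum spin liquid in the semiclassical regime. *Nat. Commun.* 9 (2018), 1575.

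[She82] E. F. Shender. Antiferromagnetic garnets with fluctuationally interacting sublattices. *Sov. Phys. JETP* 56 (1982).

[VBCC80] J. Villain, R. Bidaux, J.-P. Carton and R. Conte. Order as an effect of disorder. *J. Physique* 41 (1980).
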